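\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\n}{\mathbf{n}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[A Fisher--Hartwig formula in several variables]
{A Fisher--Hartwig formula for Berezin--Toeplitz determinants in several complex variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how zeros and poles of the symbol affect the determinant of a Toeplitz operator on the sections of $L^k$, where $L$ is a positive line bundle over a compact complex manifold of dimension $n$. For a symbol with real power singularities along a divisor we obtain a Fisher--Hartwig formula, with an explicit constant and a power saving in the error. The divisor may have arbitrary singularities, and the only condition on the exponents is that the symbol be integrable. Further, for any integrable symbol $e^{t\psi}$ with $\psi$ quasi-plurisubharmonic, the coefficient of $k^{n-1}\log k$ is shown to be a weighted sum of the squares of the generic Lelong numbers of $\psi$ along hypersurfaces. Applications are given to multiplication by a polynomial on the Hardy space of the ball and to determinantal point processes.
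\end{abstract}
\maketitle

\section{Introduction}

In \cite{FH} Fisher and Hartwig predicted that a factor $|z-z_0|^{2a}$ in the symbol of an $N\times N$ Toeplitz matrix introduces a factor $N^{a^2}$ into Szeg\H{o}'s formula for the determinant. Widom \cite{Wi} proved this and expressed the constant through the Barnes $G$-function; see \cite{DIK} for the general result on the circle.

The same problem arises for the Toeplitz operators $T_k(f)$ on $H^0(X,L^k)$, where $L$ is a line bundle with positive curvature form $\omega$ over a compact complex manifold $X$ of dimension $n$. For smooth positive symbols, the leading term of $\log\det T_k(f)$ goes back to Boutet de Monvel and Guillemin \cite{BG}, and the next order was studied by Berman \cite{Be1,Be2}. For singular symbols, the results known to us are confined to one complex variable. Webb and Wong \cite{WW} treated one root singularity for the Ginibre ensemble, and Bourgade, Dubach, Hartung and Keles \cite{BDHK} treated several for random normal matrices. When $n\geq2$ the zeros and poles lie on hypersurfaces, which may be singular and may meet one another in an arbitrary way. In this paper we solve the problem, for real exponents, in every dimension.

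\begin{thm*}
Let $\psi$ be a quasi-plurisubharmonic function on $X$, and let $\sum_j\nu_j[D_j]$ be the divisorial part of $dd^c\psi$. If $t\in\mathbb R$ and $e^{t\psi}$ is integrable, then
$$\log\det T_k(e^{t\psi})=tk^n\int_X\psi\,\frac{\omega^n}{n!}
+\Big(\frac{t^2}{2}\sum_j\nu_j^2\int_{D_j}\frac{\omega^{n-1}}{(n-1)!}+o(1)\Big)k^{n-1}\log k .$$
\end{thm*}

For the integrable symbols $e^u\prod_i|s_i|^{2a_i}$, which are the direct analogues of those of Fisher and Hartwig, we also compute the term of order $k^{n-1}$, with an error $O(k^{n-1-\kappa})$. This is Theorem 2.5. Here the exponents $a_i$ may have either sign, and nothing is assumed about the singularities of the hypersurfaces $\{s_i=0\}$.

As in \cite{Be1}, we express the determinant through weighted Bergman densities. Away from the divisor, and near most of its smooth points, these can be found by Tian's peak sections \cite{Ti}. The transverse profile is the Mittag-Leffler density known from the insertion of a point charge in the plane \cite{AKS}. Near the singular locus, however, there is no fixed local model. The main observation is that none is needed. The density is positive and its total mass is given by the Riemann--Roch theorem. By the Poincar\'e--Lelong formula, the regions that we understand account for all of this mass except $O(k^{n-1-\kappa})$, and so the remaining region is negligible. To pass to general $\psi$ one more step is required. We show that smoothing $\psi$ at the scale $k^{-1/2}$ changes the logarithm of the determinant by only $O(k^{n-1})$, throughout the range of integrability.

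In Section 2 we state two estimates and derive the main results from them. The estimates are proved in Section 3. Section 4 contains applications and some questions.

\section{Main Results}

Throughout, $X$ is a compact connected complex manifold of dimension $n\geq1$, and $L$ is a holomorphic line bundle with a smooth Hermitian metric. For a local holomorphic frame $e$ write $|e|^2=\exp(-\Phi)$. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and assume that $\omega=dd^c\Phi$ is positive. Set $\omega_j=\omega^j/j!$. Unless another measure is shown, integrals and volumes in $X$ are taken with respect to $\omega_n$. Lengths are measured in the metric $\sum\Phi_{i\bar j}dz_id\bar z_j$. Thus for $\Phi=|z|^2$ they are Euclidean and $\omega_n=\pi^{-n}dm$, where $dm$ is Lebesgue measure. The Laplacian and the scalar curvature are normalized by
$$dd^cg\wedge\omega_{n-1}=(\Delta g)\,\omega_n,\qquad S=-\Delta\log\det(\Phi_{i\bar j}).$$
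The integer $k$ is always large, and $c,C$ denote positive constants independent of $k$. Let $\mathcal H_k=H^0(X,L^k)$. The Riemann--Roch and Kodaira vanishing theorems give
\begin{equation}\label{RR}
N_k=\dim\mathcal H_k=\int_X\big(k^n+\tfrac12k^{n-1}S\big)+O(k^{n-2}).
\end{equation}

Call a real function $\varphi$ \emph{admissible} if $\varphi$ and $e^\varphi$ are integrable. It defines a norm and a Bergman density by
$$\|s\|_\varphi^2=\int_X|s|^2e^\varphi,\qquad
\rho_k^\varphi(x)=\sup_{0\neq s\in\mathcal H_k}\frac{|s(x)|^2e^{\varphi(x)}}{\|s\|_\varphi^2}.$$
We have $\rho_k^\varphi=\sum_j|e_j|^2e^\varphi$ for any basis $\{e_j\}$ orthonormal in this norm, so $\int_X\rho^\varphi_k=N_k$. The Toeplitz operator $T_k(e^\varphi)$ on $\mathcal H_k$ is defined by $\langle T_k(e^\varphi)s,s\rangle_0=\|s\|_\varphi^2$. We will study
$$\F_k(\varphi)=\log\det T_k(e^\varphi)-k^n\int_X\varphi .$$
We begin with some standard facts (compare \cite{Be1}).

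\begin{prop}\label{basic}
The functional $\F_k$ is convex. If $\varphi$ is admissible and $w$ is smooth and real, then
\begin{gather}
\F_k(\varphi)=\int_0^1\int_X\varphi\,(\rho_k^{t\varphi}-k^n)\,dt,\label{deriv}\\
\int_X(\varphi-w)\rho_k^w\leq\log\frac{\det T_k(e^\varphi)}{\det T_k(e^w)}\leq\int_X(e^{\varphi-w}-1)\rho_k^w.\label{compare}
\end{gather}
\end{prop}

\begin{proof}
Let $\{e_j\}$ be orthonormal for $\|\cdot\|_w$. The quotient in (\ref{compare}) is the determinant of $A=(\langle e_i,e_j\rangle_\varphi)$. Andr\'eief's identity reads
\begin{equation}\label{andreief}
\det A=\int_{X^{N_k}}e^{\sum_j(\varphi-w)(x_j)}\,d\mathbb P^w_k,
\end{equation}
where $\mathbb P_k^w$ has the probability density $\frac1{N_k!}|\det(e_i(x_j))|^2e^{\sum w(x_j)}$ and the one-point density $\rho_k^w$. H\"older's inequality now gives convexity, and Jensen's gives the first inequality in (\ref{compare}). The second one is $\log\det A\leq\operatorname{tr}(A-I)$. Finally, $\log\det T_k(e^{t\varphi})$ is continuous on $[0,1]$, and by Jacobi's formula its derivative on $(0,1)$ is $\int_X\varphi\rho_k^{t\varphi}$.
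\end{proof}

Let $D_1,\dots,D_r$ be distinct irreducible hypersurfaces and let $D$ be their union. Let $s_i$ be the canonical section of $\mathcal O(D_i)$, measured in any smooth Hermitian metric, and set $V_i=\int_{D_i}\omega_{n-1}$. Until the end of the proof of Theorem \ref{FH} we fix
\begin{equation}\label{symbol}
\varphi=u+\sum_{i=1}^ra_i\log|s_i|^2,\qquad u\in C^\infty(X,\mathbb R),\quad a_i\in\mathbb R,\quad e^\varphi\in L^1(X).
\end{equation}
Integrability forces $a_i>-1$. Off $D$, the function $\Delta\varphi$ agrees with a smooth function on $X$, which we denote by $\Delta'\varphi$. The Poincar\'e--Lelong formula gives
\begin{equation}\label{PL}
\int_X\Delta'\varphi+\sum_ia_iV_i=0.
\end{equation}

On a log resolution of $D$, the measure $e^{t\varphi}\omega_n$ is locally comparable to one of the form $\prod_j|z_j|^{2(\alpha_jt+\beta_j)}dm$. Hence the set of $t$ for which $e^{t\varphi}\in L^1$ is an open interval. It contains $[0,1]$, so
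\begin{equation}\label{expint}
\int_Xe^{t\varphi+c|\varphi|}\leq C,\qquad 0\leq t\leq1.
\end{equation}
Splitting $X$ at the level $|\varphi|=A\log k$, with $A$ large, we deduce that for each fixed $M$,
\begin{equation}\label{logloss}
\int_X|\varphi|F\leq C\log k\int_XF+\frac Ck\qquad\text{if }\ 0\leq F\leq k^M(1+e^{t\varphi}),\quad 0\leq t\leq1.
\end{equation}

Let $Y$ be the singular locus of $D$, and put $\delta=\min\{1,\dist(\cdot,Y)\}$, with $\delta=1$ if $Y$ is empty. \L ojasiewicz's inequality \cite{Lo} says that the modulus of a real analytic function locally dominates a power of the distance to its zero set. Thus there is $\mu\geq1$ such that
\begin{equation}\label{Loj}
|s_i(x)|\geq c\dist(x,D)^\mu,\qquad |ds_i(y)|\geq c\,\delta(y)^\mu,\qquad|s_j(y)|\geq c\,\delta(y)^\mu
\end{equation}
for $x\in X$, $y\in D_i$ and $j\neq i$. Here $|ds_i|$ is the operator norm. The regular part of $\varphi$ along $D_i$ is
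$$\varphi_i=u+a_i\log|ds_i|^2+\sum_{j\neq i}a_j\log|s_j|^2\qquad\text{on }D_i\setminus Y.$$
By (\ref{Loj}) we have $|\varphi_i|\leq C(1+|\log\delta|)$.

Put
$$\ell=k^{-1/2}\log k,\qquad\kappa=\frac1{8\mu},\qquad\eta=k^{-\kappa}.$$
We divide $X$ into the sets
\begin{align*}
\Omega&=\{x:\dist(x,D)\geq\ell\},\\
U_i&=\{\exp_y\n:\ y\in D_i,\ \delta(y)\geq\eta,\ \n\perp T_yD_i,\ |\n|<\ell\},
\end{align*}
and the remainder $Z$.

\begin{lem}\label{geom}
(1) The sets $\Omega,U_1,\dots,U_r$ are disjoint, and a point of $U_i$ determines $(y,\n)$. On $U_i$ we have
$$\omega_n=(1+O(k^{-1/3}))\,\frac{dm(\n)}{\pi}\,\omega_{n-1}(y),\qquad
\varphi=a_i\log|\n|^2+\varphi_i(y)+O(k^{-1/3}).$$

(2) For $0<\lambda\leq 1$ we have $\int_{D\cap\{\delta<\lambda\}}\omega_{n-1}\leq C\lambda^2$. In particular, $\varphi_i$ is integrable on $D_i$. Moreover, $\Vol(Z)\leq C\ell^2\eta^2$ and $\Vol(X\setminus\Omega)\leq C\ell^2$.
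\end{lem}

\begin{proof}
(1) Let $y\in D_i$ and $\delta(y)\geq\eta$. By (\ref{Loj}), $|ds_i(y)|$ and $|s_j(y)|$, $j\neq i$, are at least $ck^{-1/8}$, while the derivatives of these sections are bounded. So in a ball of radius $c'k^{-1/8}$ about $y$, the set $D$ coincides with $D_i$ and is a graph with second fundamental form $O(k^{1/8})$. Since $\ell k^{1/8}=O(k^{-1/3})$, the point $y$ is the unique point of $D$ nearest to $\exp_y\n$, and the Jacobian is as stated. By Taylor's formula, $|s_i(\exp_y\n)|$ and $|s_j(\exp_y\n)|$ equal $|ds_i(y)||\n|$ and $|s_j(y)|$ up to factors $1+O(\ell k^{1/8})$. This gives the formula for $\varphi$.

(2) We use Lelong's bounds \cite[Chapter III]{De}. For a compact analytic set of pure dimension $p$, the $2p$-dimensional volume of its part in a small ball of radius $\lambda$ centered on it is comparable to $\lambda^{2p}$. Since $\dim Y\leq n-2$, we can cover $Y$ by $C\lambda^{4-2n}$ balls of radius $\lambda$. The double of each ball contains a part of $D$ of volume at most $C\lambda^{2n-2}$, which proves the first assertion.

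By the lower bound, an $\ell$-separated subset of $D\cap\{\delta<\eta\}$ therefore has at most $C\eta^2\ell^{2-2n}$ points. Every point of $Z$ is within $\ell$ of $D\cap\{\delta<\eta\}$, so $\Vol(Z)\leq C\ell^2\eta^2$. The last bound follows from this and (1).
\end{proof}

The profile of the density across $D$ is given by the functions
$$\varrho_b(x)=e^{-x}\sum_{j=0}^\infty\frac{x^{j+b}}{\Gamma(j+b+1)},\qquad x>0,\quad b>-1.$$

\begin{prop}\label{density}
The following estimates hold uniformly for $0\leq t\leq1$:
\begin{align*}
(1)\quad&\rho_k^{t\varphi}=k^n+k^{n-1}\big(\tfrac12S-t\Delta'\varphi\big)+O(k^{n-4/3})&&\text{on }\Omega;\\
(2)\quad&\rho_k^{t\varphi}=k^n\varrho_{ta_i}(k|\n|^2)\,(1+O(k^{-1/3}))&&\text{on }U_i\setminus D;\\
(3)\quad&\rho_k^{t\varphi}\leq k^Ce^{t\varphi}&&\text{on }X\setminus D.
\end{align*}
\end{prop}

This will be proved in Section 3. Note that on $Z$ we have only the crude bound (3). For $\varphi=0$ and $D$ empty, (1) contains the familiar estimate $\rho_k^0=k^n+O(k^{n-1})$.

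Let $G$ be the Barnes function, and set
$$\E(b)=\frac b2(\log2\pi-1)-\log G(1+b).$$

\begin{lem}\label{profile}
Locally uniformly in $b>-1$, we have $|x\varrho_b'(x)|\leq|b|\varrho_b(x)$, and $\varrho_b(x)=1+O(e^{-x/2})$ for $x\geq1$. Moreover,
$$\int_0^\infty(\varrho_b(x)-1)\,dx=-b,\qquad\int_0^\infty(\varrho_b(x)-1)\log x\,dx=\E'(b).$$
\end{lem}

\begin{proof}
The differentiated series telescopes to $x\varrho_b'(x)=b\,x^be^{-x}/\Gamma(b+1)$. This proves the first bound, and shows that $\varrho_b$ tends to a limit at infinity at the stated rate. The Laplace transform of $\varrho_b$ is $\sigma^{-1}(1+\sigma)^{-b}$, so the limit is $1$. After an integration by parts, the two integrals become
$$-\int_0^\infty x\varrho_b'\,dx=-b,\qquad-\int_0^\infty(\log x-1)\,x\varrho_b'\,dx=b-b\,\frac{\Gamma'(1+b)}{\Gamma(1+b)}.$$
It remains to recall that $\frac{d}{db}\log G(1+b)=\frac12(\log2\pi-1)-b+b\,\Gamma'(1+b)/\Gamma(1+b)$.
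\end{proof}

We can now prove the Fisher--Hartwig formula.

\begin{thm}\label{FH}
For every $\varphi$ of the form (\ref{symbol}),
$$\log\det T_k(e^\varphi)=k^n\int_X\varphi+\frac12\sum_ia_i^2V_i\;k^{n-1}\log k+B(\varphi)\,k^{n-1}+O(k^{n-1-\kappa}),$$
where $\kappa>0$ depends only on $D$, and
$$B(\varphi)=\frac12\int_X\varphi\,(S-\Delta'\varphi)-\frac12\sum_ia_i\int_{D_i}\varphi_i\,\omega_{n-1}+\sum_iV_i\,\E(a_i).$$
\end{thm}

\begin{proof}
Write $\rho=\rho_k^{t\varphi}$. Let $\equiv$ denote equality up to $O(k^{n-1}\eta^2\log^Ck)$, uniformly in $t\in[0,1]$. Note that $k^{-1/3}\leq\eta^2$. Proposition \ref{density}(1), the bound on $\Vol(X\setminus\Omega)$ and (\ref{logloss}) give
\begin{equation}\label{bulk}
\int_\Omega g\,(\rho-k^n)\equiv k^{n-1}\int_Xg\,\big(\tfrac12S-t\Delta'\varphi\big)\qquad\text{for }g=1\text{ and }g=\varphi.
\end{equation}

On $U_i$ we use Lemma \ref{geom}(1), Proposition \ref{density}(2) and the variable $x=k|\n|^2$. Since
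$$k^n\int_{U_i}(1+|\varphi|)\big(1+\varrho_{ta_i}(k|\n|^2)\big)\leq Ck^{n-1}\log^3k,$$
all the errors $O(k^{-1/3})$ may be dropped. Thus
$$\int_{U_i}\varphi\,(\rho-k^n)\equiv k^{n-1}\int_{D_i\cap\{\delta\geq\eta\}}\int_0^{\log^2k}\Big(a_i\log\frac xk+\varphi_i\Big)(\varrho_{ta_i}(x)-1)\,dx\;\omega_{n-1}.$$
By Lemmas \ref{geom}(2) and \ref{profile} we may extend the integrals to $D_i$ and $(0,\infty)$, and we obtain
\begin{equation}\label{tube}
\int_{U_i}\varphi\,(\rho-k^n)\equiv k^{n-1}\Big(ta_i^2V_i\log k+a_iV_i\,\E'(ta_i)-ta_i\int_{D_i}\varphi_i\,\omega_{n-1}\Big).
\end{equation}
In the same way,
\begin{equation}\label{tubemass}
\int_{U_i}(\rho-k^n)\equiv-k^{n-1}ta_iV_i.
\end{equation}

It remains to consider $Z$. Since $\int_X\rho=N_k$, formulas (\ref{RR}), (\ref{bulk}), (\ref{tubemass}) and (\ref{PL}) show that
$$\int_Z(\rho-k^n)\equiv tk^{n-1}\Big(\int_X\Delta'\varphi+\sum_ia_iV_i\Big)=0.$$
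Also $k^n\Vol(Z)\equiv0$ by Lemma \ref{geom}(2), and hence $\int_Z(\rho+k^n)\equiv0$. By Proposition \ref{density}(3), we may apply (\ref{logloss}) to the non-negative function $(\rho+k^n)1_Z$. This yields
$$\Big|\int_Z\varphi\,(\rho-k^n)\Big|\leq\int_Z|\varphi|(\rho+k^n)\equiv0.$$
Now add (\ref{bulk}) with $g=\varphi$ to the formulas (\ref{tube}), integrate in $t$, and use (\ref{deriv}).
\end{proof}

We turn to general singularities. A function $\psi\not\equiv-\infty$ is quasi-plurisubharmonic (quasi-psh) if it is locally the sum of a psh function and a smooth function. We need two known results.

The first is Siu's theorem (\cite{Si}, \cite[Chapter III]{De}). Let $\nu(y)$ be the Lelong number of $dd^c\psi$ at $y$. Then the sets $\{\nu\geq c\}$, $c>0$, are analytic, and
$$dd^c\psi=\sum_j\nu_j[D_j]+\Theta.$$
Here the $D_j$ are at most countably many distinct irreducible hypersurfaces, $\nu=\nu_j>0$ almost everywhere on $D_j$, and $\Theta\geq-C\omega$ puts no mass on any hypersurface. Since $\nu$ is bounded and $\sum\nu_jV_j<\infty$, the quantity
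$$\Sigma(t\psi)=t^2\sum_j\nu_j^2V_j,\qquad t\in\mathbb R,$$
is finite. The second is Berndtsson's openness theorem \cite{Bn}: if $e^{-\psi}\in L^1(X)$, then $e^{-p\psi}\in L^1(X)$ for some $p>1$.

Fix a finite partition of unity $\{\chi_\alpha\}$, each member compactly supported in a coordinate ball. Fix also a non-negative radial mollifier $\theta_\varepsilon$ supported in $|z|\leq\varepsilon$. Define the linear smoothing
$$\varphi_\varepsilon=\sum_\alpha\chi_\alpha\cdot(\varphi*\theta_\varepsilon),$$
where each convolution is taken in the corresponding chart.

\begin{prop}\label{smooth}
There is a constant $C_0$, depending only on $(X,\omega)$ and these choices, with the following property. Suppose that $\varphi$ or $-\varphi$ is quasi-psh. Then for every sufficiently large fixed $R$, and $\varepsilon=Rk^{-1/2}$, we have:

(1) $\F_k(\varphi_\varepsilon)\leq(C_0\Sigma(\varphi)+o(1))\,k^{n-1}\log k$;

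(2) if $e^\varphi\in L^1(X)$, then $\F_k(\varphi)=\F_k(\varphi_\varepsilon)+O(k^{n-1})$.
\end{prop}

This too is proved in Section 3. Together with Theorem \ref{FH}, it gives the theorem stated in the Introduction.

\begin{thm}\label{general}
If $\varphi$ or $-\varphi$ is quasi-psh and $e^\varphi\in L^1(X)$, then
$$\lim_{k\to\infty}\frac{\F_k(\varphi)}{k^{n-1}\log k}=\frac12\Sigma(\varphi).$$
\end{thm}

\begin{proof}
Write $\varphi=\pm\psi$ with $\psi$ quasi-psh. For a fixed $J$, put
$$f=\pm\sum_{j\leq J}\nu_j\log|s_j|^2,\qquad g=\varphi-f.$$
By Siu's theorem, $\pm g$ agrees almost everywhere with a quasi-psh function, and $\Sigma(g)=\sum_{j>J}\nu_j^2V_j$. With the plus sign, $f$ is bounded above, and with the minus sign $f\leq\varphi+C$. In either case $e^{pf}\in L^1$ for some $p>1$ independent of $J$.

Fix $0<\lambda<1-1/p$, and take $R$ large enough for all the functions below. By convexity,
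\begin{align*}
\F_k(\varphi_\varepsilon)&\leq(1-\lambda)\,\F_k\Big(\frac{f_\varepsilon}{1-\lambda}\Big)+\lambda\,\F_k\Big(\frac{g_\varepsilon}\lambda\Big),\\
\F_k((1-\lambda)f_\varepsilon)&\leq(1-\lambda)\,\F_k(\varphi_\varepsilon)+\lambda\,\F_k\Big(-\frac{1-\lambda}\lambda\,g_\varepsilon\Big).
\end{align*}
We estimate the terms containing $g$ by Proposition \ref{smooth}(1). In the other terms we remove the smoothing by Proposition \ref{smooth}(2), and then apply Theorem \ref{FH} to the multiples of $f$. It follows that the upper and lower limits of $\F_k(\varphi)/(k^{n-1}\log k)$ lie between
$$\frac{1-\lambda}2\,\Sigma(f)-\frac{C_0}\lambda\,\Sigma(g)\qquad\text{and}\qquad\frac{\Sigma(f)}{2(1-\lambda)}+\frac{C_0}\lambda\,\Sigma(g).$$
Let first $J\to\infty$ and then $\lambda\to0$.
\end{proof}

\section{Proofs of Propositions \ref{density} and \ref{smooth}}

We start with a lemma which makes local sections global. Its conclusion is in the supremum norm, so it can be used with any integrable weight. As usual, $O(k^{-\infty})$ means $O(k^{-M})$ for every $M$.

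\begin{lem}\label{extend}
Let $P$ be a polydisc of radius comparable to $\ell$, in holomorphic coordinates in which the metric is uniformly comparable to the Euclidean one. Let $0\leq\chi\leq1$ be a cut-off function supported in $P$ and equal to $1$ on $\frac12P$, with $|d\chi|\leq C/\ell$. If $\sigma$ is a holomorphic section of $L^k$ over $P$ with $|\sigma|=O(k^{-\infty})$ on $P\setminus\frac12P$, then there is $s\in\mathcal H_k$ with $\sup_X|s-\chi\sigma|=O(k^{-\infty})$.
\end{lem}

\begin{proof}
We use H\"ormander's estimate \cite[Chapter VIII]{De} in the following form. Suppose that $w$ is smooth and $dd^cw\leq\frac k4\omega$. If a smooth section $v$ of $L^k$ is orthogonal to $\mathcal H_k$ for $\|\cdot\|_w$, then
\begin{equation}\label{Hor}
\|v\|_w^2\leq\frac{C_1}k\,\|\bar\partial v\|_w^2,
\end{equation}
where $C_1$ depends only on $(X,\omega)$.

Take $w=0$, let $s$ be the orthogonal projection of $\chi\sigma$ onto $\mathcal H_k$, and put $v=\chi\sigma-s$. Then $\sup|\bar\partial v|$ and $\|v\|_0$ are $O(k^{-\infty})$. On any ball of radius $k^{-1/2}$, the bundle $L^k$ has a holomorphic frame of length comparable to $1$. So the Bochner--Martinelli formula gives
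\begin{equation}\label{sup}
\sup|v|\leq C\big(k^{n/2}\|v\|_0+k^{-1/2}\sup|\bar\partial v|\big)
\end{equation}
for every smooth section $v$, and the lemma follows.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{density}(1).}
We follow the method of \cite{Ti}; the coefficient $\frac12S$ is that of \cite{Lu}. Let $x\in\Omega$. Choose Bochner coordinates centered at $x$ and a frame $e$, with bounds uniform in $x$, such that
$$\Phi=|z|^2+\Phi_4+O(|z|^5),$$
where $\Phi_4$ is a polynomial of bidegree $(2,2)$. With $\Delta_0=\sum\partial_j\bar\partial_j$, we have
$$\omega_n=\big(1+\Delta_0\Phi_4+O(|z|^3)\big)\pi^{-n}dm,\qquad S(x)=-\Delta_0^2\Phi_4.$$

Let $P$ be the polydisc of radius $\ell/(4n)$. Its distance from $D$ is at least $\ell/2$, so the local defining functions of the $D_i$ have holomorphic logarithms on $P$. Therefore
$$t\varphi=\log|g|^2+q+O(|z|^3)\qquad\text{on }P.$$
Here $g$ is holomorphic without zeros, and $q$ is a polynomial of bidegree $(1,1)$ with bounded coefficients and $\Delta_0q=t\Delta'\varphi(x)$. The remainder is uniform in $x$, because it comes only from $u$ and from the metrics of the bundles $\mathcal O(D_i)$. By (\ref{Loj}), $k^{-C}\leq|g|\leq k^C$ on $P$.

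Write a section over $P$ as $s=Fg^{-1}e^{\otimes k}$. Since $k\ell^5+\ell^3=O(k^{-4/3})$, we have
$$|s|^2e^{t\varphi}\omega_n=(1+O(k^{-4/3}))\,|F|^2W\,\frac{dm}{\pi^n},\qquad W=\exp(-k|z|^2-k\Phi_4+q+\Delta_0\Phi_4),$$
and $|s(x)|^2e^{t\varphi(x)}=|F(0)|^2$. Expanding the exponential and computing the Gaussian moments, we find
\begin{align*}
I:=\int_PW\,\frac{dm}{\pi^n}&=k^{-n}\Big(1+\frac1k\Big(-\frac12\Delta_0^2\Phi_4+\Delta_0q+\Delta_0^2\Phi_4\Big)+O(k^{-4/3})\Big)\\
&=k^{-n}\Big(1-\frac1k\Big(\frac12S(x)-t\Delta'\varphi(x)\Big)+O(k^{-4/3})\Big).
\end{align*}
Both $P$ and $W$ are invariant under $z\mapsto e^{i\vartheta}z$. Hence $|F(0)|^2I\leq\int_P|F|^2W\pi^{-n}dm$, and so $\rho_k^{t\varphi}(x)\leq(1+O(k^{-4/3}))/I$.

For the reverse inequality take $F=1$. The section $\sigma=g^{-1}e^{\otimes k}$ satisfies $|\sigma|^2\leq k^Ce^{-k|z|^2/2}$, so Lemma \ref{extend} applies. In view of (\ref{expint}), the resulting global section has $|s(x)|^2e^{t\varphi(x)}=1+O(k^{-\infty})$ and $\|s\|^2_{t\varphi}\leq(1+O(k^{-4/3}))I$. \hfill$\Box$

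\vskip2mm
For (2) we need a result in one variable. The space of entire functions square integrable with respect to $\pi^{-1}|\zeta|^{2b}e^{-|\zeta|^2}dm(\zeta)$ has the reproducing kernel
$$K_b(\zeta,\xi)=\sum_{j=0}^\infty\frac{(\zeta\bar\xi)^j}{\Gamma(j+b+1)},$$
and $K_b(\xi,\xi)|\xi|^{2b}e^{-|\xi|^2}=\varrho_b(|\xi|^2)$. Let $K_b^\Lambda$ be the Bergman kernel of the disc $|\zeta|<\Lambda$ for the same measure.

\begin{lem}\label{model}
Let $b$ range over a compact subset of $(-1,\infty)$. For large $\Lambda$, $|\xi|\leq\Lambda/8$ and $|\zeta|\leq\Lambda$, we have:

(1) $K_b(\xi,\xi)\geq\Lambda^{-C}e^{|\xi|^2}$ and $|K_b(\zeta,\xi)|^2e^{-|\zeta|^2}\leq\Lambda^Ce^{-(|\zeta|-|\xi|)^2}K_b(\xi,\xi)$;

(2) $K_b^\Lambda(\xi,\xi)\leq(1+Ce^{-c\Lambda^2})K_b(\xi,\xi)$.
\end{lem}

\begin{proof}
(1) By Lemma \ref{profile}, $\sum_jx^j/\Gamma(j+b+1)$ is comparable to $(1+x)^{-b}e^x$ for $x\geq0$. Use this with $x=|\xi|^2$ and with $x=|\zeta||\xi|$.

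(2) We have $K_b^\Lambda(\xi,\xi)=\sum_j|\xi|^{2j}/\gamma_j$, where $\gamma_j=\int_0^{\Lambda^2}x^{j+b}e^{-x}dx$. If $j\leq\Lambda^2/2$, then
$$1-\frac{\gamma_j}{\Gamma(j+b+1)}\leq2^{j+b+1}e^{-\Lambda^2/2}\leq C\,(2/e)^{\Lambda^2/2}.$$
If $j>\Lambda^2/2$, integration over $[\Lambda^2/2,\Lambda^2/2+1]$ gives $\gamma_j\geq c\Lambda^{-2}(\Lambda^2/2)^je^{-j}$. Hence $|\xi|^{2j}/\gamma_j\leq C\Lambda^2(e/32)^j$. These terms sum to $O(e^{-c\Lambda^2})$, while $K_b(\xi,\xi)\geq c$.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{density}(2).}
Let $x=\exp_y\n\in U_i\setminus D$ and $b=ta_i$. Take Bochner coordinates $z'$ at $y$ with $T_yD_i=\{z_1'=0\}$, and the corresponding frame $e$. Regard $s_i$ as a holomorphic function by means of one of finitely many fixed local frames, and put
$$z_1=\frac{s_i}{\partial_1s_i(y)},\qquad z_j=z_j'\quad(j\geq2).$$
By (\ref{Loj}), the map $z'\mapsto z$ is tangent to the identity and has second derivatives $O(k^{1/8})$. So $z$ is a coordinate system on the polydisc $P$ of radius $16\ell$. Since $k^{9/8}\ell^3=O(k^{-1/3})$, for $s=Fe^{\otimes k}$ we have on $P$
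\begin{equation}\label{local}
\begin{split}
|s|^2e^{t\varphi}&=(1+O(k^{-1/3}))\,e^{t\varphi_i(y)}\,|F|^2|z_1|^{2b}e^{-k|z|^2},\\
\omega_n&=(1+O(k^{-1/3}))\,\pi^{-n}dm.
\end{split}
\end{equation}

Set $\zeta=\sqrt k\,z$, $\xi=\sqrt k\,z(x)$ and $\Lambda=16\log k$, so that $|\xi_j|\leq\Lambda/8$ for all $j$. The weight in (\ref{local}) is a product. We apply Lemma \ref{model}(2) in each variable, with exponent $b$ in the first and $0$ in the others. As $\varrho_0=1$, this gives
$$\rho_k^{t\varphi}(x)\leq(1+O(k^{-1/3}))\,k^n\varrho_b(|\xi_1|^2).$$

For the reverse inequality let $\sigma=Fe^{\otimes k}$, where
$$F=\frac{K_b(\zeta_1,\xi_1)}{K_b(\xi_1,\xi_1)^{1/2}}\prod_{j\geq2}\frac{K_0(\zeta_j,\xi_j)}{K_0(\xi_j,\xi_j)^{1/2}}.$$
Put $Q=e^{t\varphi_i(y)}k^{-n-b}$, and note that $Q\geq k^{-C}$. By (\ref{local}),
$$\int_P|\sigma|^2e^{t\varphi}\leq(1+O(k^{-1/3}))Q,\qquad|\sigma(x)|^2e^{t\varphi(x)}=(1+O(k^{-1/3}))\,Qk^n\varrho_b(|\xi_1|^2).$$
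By Lemma \ref{model}(1), $|\sigma(x)|\geq k^{-C}$, and $|\sigma|=O(k^{-\infty})$ on $P\setminus\frac12P$. So the global section furnished by Lemma \ref{extend} satisfies the same two estimates, with $X$ in place of $P$. This proves the reverse inequality.

Finally, $|z_1(x)|=(1+O(k^{-1/3}))|\n|$. The first bound in Lemma \ref{profile} therefore allows us to replace $|\xi_1|^2$ by $k|\n|^2$. \hfill$\Box$

\vskip2mm
\noindent\textbf{Proof of Proposition \ref{density}(3).}
For $s\in\mathcal H_k$ we have $\sup|s|^2\leq Ck^n\|s\|_0^2$ by (\ref{sup}). By (\ref{expint}), the set $\{\varphi<-A\log k\}$ has volume at most $k^{-n-1}$ if $A$ is large. So this set carries at most half of $\|s\|_0^2$. Off it, $e^{t\varphi}\geq k^{-A}$. Hence $\sup|s|^2\leq2Ck^{n+A}\|s\|_{t\varphi}^2$. \hfill$\Box$

\vskip3mm
In the rest of this section we prove Proposition \ref{smooth}. The letter $C_0$ stands for constants which do not depend on the quasi-psh function, whereas $C$ may depend on it.

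\begin{lem}\label{mollify}
Let $\psi$ be quasi-psh. As $\varepsilon\to0$, we have:

(1) $\psi\leq\psi_\varepsilon+C\varepsilon^2$ and $\int_X|\psi-\psi_\varepsilon|\leq C\varepsilon^2$;

(2) $|\nabla^j\psi_\varepsilon|\leq C\varepsilon^{-j}$ for $j=1,2$;

(3) $\int_X|\nabla\psi_\varepsilon|^2\leq(C_0\Sigma(\psi)+o(1))\log(1/\varepsilon)$.
\end{lem}

\begin{proof}
We work in one chart. Let $K$ be a closed ball containing the support of $\chi_\alpha$ in its interior. Choose $A,A'\geq0$ so that
\begin{equation}\label{psh}
v=\psi+A|z|^2-A'
\end{equation}
is psh and negative in a neighborhood of $K$.

(1) The first inequality follows from $v\leq v*\theta_\varepsilon$. Write $\chi_\alpha\omega_n=h\,dm$. Since $h$ is smooth and $\theta_\varepsilon$ is radial,
$$\int h\,(\psi*\theta_\varepsilon-\psi)\,dm=\int\psi\,(h*\theta_\varepsilon-h)\,dm=O(\varepsilon^2).$$
Combined with the first inequality, this gives the second.

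(2) Let $\tau$ be the restriction to $K$ of the positive measure $\Delta_0v$. By Lelong's monotonicity theorem \cite[Chapter III]{De},
\begin{equation}\label{growth}
\tau(B(y,r))\leq Cr^{2n-2},\qquad\limsup_{r\to0}r^{2-2n}\tau(B(y,r))\leq C_0\,\nu(y).
\end{equation}
In the interior of $K$, the function $\psi$ is the sum of a smooth function and a multiple of the Newtonian potential of $\tau$ (the logarithmic potential if $n=1$). Thus on the support of $\chi_\alpha$,
\begin{equation}\label{potential}
|\nabla^j(\psi*\theta_\varepsilon)(x)|\leq C+C_0\int(\varepsilon+|x-y|)^{2-2n-j}\,d\tau(y),\qquad j=1,2.
\end{equation}
By (\ref{growth}) this is $O(\varepsilon^{-j})$. The functions $\psi*\theta_\varepsilon$ are bounded in $L^2$, and they are $O(\varepsilon^{-1})$ by the same representation. So the terms in which $\chi_\alpha$ is differentiated are harmless, both here and in (3).

(3) Let $r_0=2\operatorname{diam}K$. For $y,y'\in K$ put $d=\max\{\varepsilon,|y-y'|\}$. Splitting the integral at $|x-y|=2d$, we get
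$$\int_K(\varepsilon+|x-y|)^{1-2n}(\varepsilon+|x-y'|)^{1-2n}\,dm(x)\leq C_0\int_d^{r_0}r^{1-2n}\,dr.$$
Hence the square of the right side of (\ref{potential}), with $j=1$, has integral at most
$$C+C_0\int_\varepsilon^{r_0}\Big(\int r^{2-2n}\tau(B(y,r))\,d\tau(y)\Big)\frac{dr}r.$$
By (\ref{growth}) and Fatou's lemma, the upper limit of the inner integral as $r\to0$ is at most $C_0\int\nu\,d\tau$. The set $\{\nu>0\}$ consists of the $D_j$ and countably many analytic sets of codimension at least two. The latter have $\tau$-measure zero by (\ref{growth}). Siu's decomposition then gives $\int\nu\,d\tau\leq C_0\Sigma(\psi)$, as required.
\end{proof}

The next lemma is what allows us to reach the threshold of integrability. The use of Jensen's inequality in its proof is borrowed from Skoda \cite{Sk}.

\begin{lem}\label{expsmooth}
If $\psi$ is quasi-psh and $e^{-\psi}\in L^1(X)$, then
$$\int_X(e^{\psi_\varepsilon-\psi}-1)_+\leq C\varepsilon^2.$$
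\end{lem}

\begin{proof}
Fix $p>1$ with $e^{-p\psi}\in L^1$. Since $(e^x-1)_+$ is convex, it suffices to work in one chart. Take $K$ and $v$ as in (\ref{psh}). Choose $d>0$ so that $v$ is psh and negative near $K'$, the closed $2d$-neighborhood of $K$. We have $\psi*\theta_\varepsilon-\psi\leq v*\theta_\varepsilon-v$.

For a unit vector $\xi$, let $v^{\xi,r}(x)$ be the mean of $v$ over the circle $x+re^{i\vartheta}\xi$. The function $v*\theta_\varepsilon$ is at most the spherical mean of radius $\varepsilon$, which is the average of $v^{\xi,\varepsilon}$ over $\xi$. By convexity again, it is enough to prove that
\begin{equation}\label{slice}
\int_K\big(e^{v^{\xi,\varepsilon}-v}-1\big)\,dm\leq C\varepsilon^2\int_{K'}e^{-pv}\,dm
\end{equation}
uniformly in $\xi$. By Fubini's theorem we may prove this on each complex line parallel to $\xi$ on which $v$ is not identically $-\infty$.

On such a line let $\tau=dd^cv$. Jensen's formula reads
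$$v^{\xi,r}(z)-v(z)=\int\log^+\frac{r^2}{|z-y|^2}\,d\tau(y).$$
Put $h=v^{\xi,\varepsilon}-v\geq0$ and $m(z)=\tau(B(z,\varepsilon))$, where $\varepsilon<d$.

If $m(z)>1/p$, then
$$v^{\xi,\varepsilon}(z)\leq v^{\xi,d}(z)-m(z)\log\frac{d^2}{\varepsilon^2}\leq\frac1p\log\frac{\varepsilon^2}{d^2}.$$
Therefore $e^{h(z)}\leq e^{ph(z)}\leq d^{-2}\varepsilon^2e^{-pv(z)}$, which is the bound we need.

If $m(z)\leq1/p$, then $p\tau$ has mass at most one on $B(z,\varepsilon)$. Jensen's inequality for the convex function $e^x-1$, which vanishes at $0$, gives
$$e^{h(z)}-1\leq p\int_{B(z,\varepsilon)}\Big(\frac\varepsilon{|z-y|}\Big)^{2/p}d\tau(y).$$
Fix a cut-off function $\chi\geq0$ supported in $K'$ and equal to $1$ within distance $d$ of $K$. Since $p>1$, the integral of the right side over the slice of $K$ is at most
$$C\varepsilon^2\int\chi\,d\tau=C\varepsilon^2\int v\,dd^c\chi\leq C\varepsilon^2\int e^{-pv}\,dm,$$
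where the integrals are over the slice of $K'$. This proves (\ref{slice}).
\end{proof}

\noindent\textbf{Proof of Proposition \ref{smooth}.}
Write $\varphi=\pm\psi$ and $w=\varphi_\varepsilon$. By Lemma \ref{mollify}(2), for large $R$ we have $|\nabla w|\leq\sqrt k$ and $\pm dd^cw\leq\frac k4\omega$. In particular, $w$ oscillates by at most $2$ on a ball of radius $k^{-1/2}$. The sub-mean value inequality on such balls gives
\begin{equation}\label{upper}
\rho_k^{tw}\leq C_0k^n,\qquad0\leq t\leq1.
\end{equation}

(1) Let $f(t)=\log\det T_k(e^{tw})$. We bound $f''$ by H\"ormander's estimate, in the spirit of \cite{Be1,Be2}. Let $\{e_j\}$ be an orthonormal basis of $\mathcal H_k$ for $\|\cdot\|_{tw}$, and let $\Pi_t$ be the corresponding orthogonal projection onto $\mathcal H_k$. Differentiating twice and using (\ref{Hor}) and (\ref{upper}), we get
$$f''(t)=\sum_j\|(I-\Pi_t)(we_j)\|_{tw}^2\leq\frac{C_0}k\int_X|\nabla w|^2\rho_k^{tw}\leq C_0k^{n-1}\int_X|\nabla w|^2.$$
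Moreover, $f(0)=0$ and $f'(0)=\int_Xw\rho_k^0=k^n\int_Xw+O(k^{n-1})$. Now apply Taylor's formula and Lemma \ref{mollify}(3).

(2) By Lemma \ref{mollify}(1), $\int_X|\varphi-w|=O(1/k)$. We also have $\int_X(e^{\varphi-w}-1)_+=O(1/k)$. For $\varphi=\psi$ this follows from Lemma \ref{mollify}(1), and for $\varphi=-\psi$ from Lemma \ref{expsmooth}. The assertion is now a consequence of (\ref{compare}) and (\ref{upper}). \hfill$\Box$

\section{Further discussion}

\subsection{Multiplication by a polynomial}
Let $p$ be a non-zero homogeneous polynomial in $n+1$ variables. Write $p=p_1^{m_1}\cdots p_r^{m_r}$, where the $p_i$ are irreducible and pairwise non-proportional. Let $M_{p,k}$ be multiplication by $p$ on the Hardy space $H^2(\partial\mathbb B_{n+1})$, restricted to the homogeneous polynomials of degree $k$. Denote by $d\sigma$ the normalized measure on the sphere.

\begin{cor}
We have
$$\log\det(M_{p,k}^*M_{p,k})=\binom{k+n}n\int\log|p|^2\,d\sigma+\frac{\sum_im_i^2\deg p_i}{2\,(n-1)!}\,k^{n-1}\log k+O(k^{n-1}).$$
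\end{cor}

\begin{proof}
Take $X=\mathbb P^n$ and $L=\mathcal O(1)$ with the Fubini--Study metric. Then $M_{p,k}^*M_{p,k}=T_k(|p|^2)$, $\Vol(X)=1/n!$ and $V_i=\deg p_i/(n-1)!$. Apply Theorem \ref{FH}.
\end{proof}

Thus the first term is the Mahler measure of $p$ on the sphere, and the second detects repeated factors.

A simple case provides a check on the constant in Theorem \ref{FH}. For $n=2$ and $p=z_0$ the operator is diagonal in the monomials, and Stirling's formula gives
$$\sum_{j=0}^k(k+1-j)\log\frac{j+1}{k+3}=-\frac34k^2+\frac12k\log k+\Big(-3+\frac{\log2\pi-1}2\Big)k+O(\log k).$$
This agrees with the theorem, since here $\int_X\varphi=-\frac34$, $S=6$, $\Delta'\varphi=-2$, $\varphi_1=0$ and $V_1=1$.

\subsection{Determinantal point processes}
The measure $\mathbb P_k^0$ in (\ref{andreief}) is the determinantal point process on $X$ studied in \cite{Be1}. For a quasi-psh function $\psi$, consider the random variable
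$$\mathcal L_k=\sum_{j=1}^{N_k}\psi(x_j)-k^n\int_X\psi.$$
When $\psi=\log|s|^2$ for a holomorphic section $s$ of a line bundle, it plays the role of the logarithm of the characteristic polynomial of a random matrix.

\begin{cor}
If $\Sigma(\psi)>0$, then for every $x>0$,
$$\lim_{k\to\infty}\frac{\log\mathbb P_k^0(\mathcal L_k>xk^{n-1}\log k)}{k^{n-1}\log k}=-\frac{x^2}{2\Sigma(\psi)}.$$
\end{cor}

\begin{proof}
By (\ref{andreief}), the logarithm of the expectation of $e^{t\mathcal L_k}$ is $\F_k(t\psi)$. The function $e^{t\psi}$ is integrable for all $t>-c$, for some $c>0$ \cite{Sk}. For these $t$, Theorem \ref{general} gives $\F_k(t\psi)/(k^{n-1}\log k)\to\frac12t^2\Sigma(\psi)$. The derivative of this limit takes every positive value, so the result follows from the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ}.
\end{proof}

We close with two questions.

First, Theorem \ref{FH} shows that the singular locus of $D$ makes no separate contribution at order $k^{n-1}$. At which order does it appear, and through which invariants? Our argument bounds only the total mass of the density near this locus, and so it cannot answer this.

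Second, on the circle the Fisher--Hartwig formula also holds for complex exponents \cite{DIK}. Does Theorem \ref{FH} extend to complex $a_i$? The positivity of the Bergman density is lost in that case, and a different treatment of the set $Z$ would be required.

\end{document}
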